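\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{para}[theorem]{}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HM}{\mathcal{H}^1}
\newcommand{\LM}{\mathcal{L}^2}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\uD}{\mathrm{D}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Partial regularity for critical points of the planar Mumford--Shah functional}
\author{Claude}
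\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study $SBV$ functions on a planar domain at which the Mumford--Shah functional is stationary
under outer and inner variations. We prove that the jump set is essentially closed and that its
closure is a $C^{1,\alpha}$ curve outside a closed set of zero length. This extends the classical
partial regularity theorem from minimisers to all critical points. No stability, connectedness, or
energy growth is assumed. The proof controls the energy carried by each range of values of the
function. Together with the isoperimetric inequality, this shows that the holes in a flat piece of
the jump set have negligible length. The flux through the holes survives a blow-up as a positive
measure, and the conservation law for the stress tensor forces the gradient of the limit to be
bounded.
\end{abstract}

\section{Introduction}

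Let $\Omega \subseteq \R^2$ be open and bounded, $0 \le \lambda < \infty$, and $g : \Omega \to \R$
be Lipschitz. The Mumford--Shah functional~\cite{MS89} is
\[
    \mathrm{MS}(u) = \int_\Omega |\nabla u|^2 + \HM(J_u) + \lambda \int_\Omega (u-g)^2
    \quad \text{for $u \in SBV(\Omega)$} \,,
\]
where $J_u$ is the jump set of~$u$. A function $u$ with $\mathrm{MS}(u) < \infty$ is a
\emph{critical point} if the derivative of $\mathrm{MS}$ vanishes along all compactly supported
outer variations $u + tv$ with $J_v \subseteq J_u$ and inner variations $u \circ \Phi_t^{-1}$;
see~\cite[section~1.2]{BMR22}, \cite[section~1.6]{DF23}, and~\ref{mr:MS}.

For minimisers, De~Giorgi, Carriero, and Leaci~\cite{DCL89} obtained a lower bound on the energy
density and deduced that $J_u$ differs from its closure by a set of zero length.
Bonnet~\cite{Bon96}, David~\cite{Dav96}, and Ambrosio, Fusco, and Pallara~\cite{AFP97} showed that
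the closure is a regular curve near almost all of its points. The full interior structure
conjectured by Mumford and Shah is established in the recent preprints~\cite{Dea26}
and~\cite{OAI26}.

The functional is not convex, and the numerical schemes used for it in image segmentation and
fracture mechanics need not find minimisers. This has led to the study of limits of critical points
of its phase-field approximation by Babadjian, Millot, and Rodiac~\cite{BMR22} and by Babadjian,
Rakovsky, and Rodiac~\cite{BRR26}. Other results on critical points assume that the jump set is
smooth. For example, Bonacini and Morini~\cite{BM15} proved that regular critical points with
positive definite second variation are local minimisers. If $\lambda = 0$ and $\nabla u = 0$, then
$J_u$ is a stationary varifold, and its structure is given by Allard and Almgren~\cite{AA76}.

For a general critical point it was, to our knowledge, open whether $J_u$ is regular almost
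everywhere, and even whether it is essentially closed.

The proofs for minimisers use competitors, both to bound the energy in a disc by a multiple of its
radius and to close holes in the jump set. For critical points the resulting
$\varepsilon$-regularity theorem is false: a line with an arbitrarily short gap is the jump set of a
critical point with arbitrarily small Dirichlet energy; see~\ref{rem:example}. In this example the
energy is spread over many scales around the gap, and no single circle detects much of it.

We therefore measure only the Dirichlet energy $\eta$ on one circle, and we require that $u$ jump by
a definite amount between two arcs of this circle; see~\ref{def:flat}. The push-forward by $u$ of
the Dirichlet energy in the disc then has density at most $C\eta^{1/2}$. An iteration over level
sets produces an arc that crosses the disc and lies in $J_u$ up to length $o(\eta)$;
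see~\ref{lem:levels} and~\ref{lem:arc}. In the limit $\eta \to 0$, the field $\eta^{-1/2}\nabla u$
need not satisfy the Neumann condition, but its normal component is a positive measure.
In~\ref{lem:complex} we combine this sign with two identities coming from inner variations to show
that the limit field is bounded. The decay of $\eta$ follows in~\ref{lem:decay}.

\begin{theorem}[cf.~\ref{cor:closed} and~\ref{cor:main}]
    \label{thm:intro}
    There is an absolute constant $0 < \alpha < 1$ with the following property. If $u$ is a critical
    point of $\mathrm{MS}$ and $K$ is the closure of $J_u$ in~$\Omega$, then
    $\HM(K \setminus J_u) = 0$, and there is a relatively closed set $\Sigma \subseteq K$ with
    $\HM(\Sigma) = 0$ such that $K \setminus \Sigma$ is a one dimensional submanifold of
    class~$C^{1,\alpha}$.
\end{theorem}

The first assertion follows from a computation on circles which goes back to Bonnet~\cite{Bon96} and
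to David and L\'eger~\cite{DL02}. The second is the main result. We make no claim in dimensions
greater than two.

\section{Notation and critical points}

\begin{para}
    This section contains the class of equations that we treat and the identities that their
    solutions satisfy on circles. We identify $\R^2$ with~$\C$. The open disc and the circle with
    centre $x$ and radius $r$ are $B(x,r)$ and $S(x,r)$. On a circle, $n$ is the outer unit normal,
    and $u_n$ and $u_t$ are the normal and the tangential component of~$\nabla u$. Integrals without
    an indicated measure are taken with respect to $\LM$ on planar sets and to $\HM$ on circles and
    segments. We write $|A| = \LM(A)$. The letter $C$ denotes absolute constants.

    For $BV$ functions we follow~\cite{AFP00}. From there we use the coarea formula~(3.40), the
    isoperimetric inequality~(3.46), the theorems of Federer~(3.61) and of Federer and
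    Vol'pert~(3.78), the chain rule~(3.99), and slicing~(3.108). The space $SBV^2(\Omega)$ consists
    of all $u \in SBV(\Omega)$ with $\nabla u \in L^2$ and $\HM(J_u) < \infty$. For such $u$ we take
    the precise representative, we let $\tau$ be a unit tangent field of $J = J_u$, and we set
    \[
        \mu = \HM \res J \,, \qquad K = \Omega \cap \spt\mu \,, \qquad
        E(A) = \int_A |\nabla u|^2 + \mu(A) \,.
    \]
    The coarea formula on $J$ gives
    \begin{equation}
        \label{eq:count}
        \int_0^r \card \bigl( J \cap S(x,s) \bigr) \ud s \le \mu(B(x,r)) \,.
    \end{equation}
    For $\xi \in \R^2$ let $T(\xi) = |\xi|^2 I - 2\, \xi \otimes \xi$. This matrix has trace zero.
    In complex notation, for a vector field~$X$,
    \begin{equation}
        \label{eq:complex}
        T(\xi) : \uD X = -2 \re (\bar\xi^2 X_{\bar z}) \,, \quad
        \tau \cdot \uD X \tau = \re (X_z + \bar\tau^2 X_{\bar z}) \,, \quad
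        X \cdot T(\xi) n = - \re (\bar\xi^2 X n) \,.
    \end{equation}
\end{para}

\begin{definition}
    \label{def:critical}
    Let $0 \le \delta < \infty$. A function $u \in SBV^2(\Omega)$ is \emph{$\delta$-critical} if
    there are Borel maps $f : \Omega \to \R$ and $G : \Omega \to \R^{2 \times 2}$ with
    $\|G\|_\infty + \|f\|_\infty (1 + \|u\|_\infty) \le \delta$, where $0 \cdot \infty = 0$, such that
    \begin{gather}
        \label{eq:outer}
        \int \nabla u \cdot \nabla v = \int f v \,,
        \\
        \label{eq:inner}
        \int \bigl( T(\nabla u) + G \bigr) : \uD X + \int \tau \cdot \uD X \tau \ud\mu = 0
    \end{gather}
    for every bounded $v \in SBV^2(\Omega)$ with compact support and $\HM(J_v \setminus J) = 0$, and
    every $X \in C^1_c(\Omega,\R^2)$.
\end{definition}

\begin{para}
    \label{mr:scaling}
    Suppose $u$ is $\delta$-critical. In $\Omega \setminus K$ it is a Sobolev solution of
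    $-\Delta u = f$, hence of class~$C^1$. Therefore $K$ is the closure of $J$ in~$\Omega$. The
    definition is invariant under isometries of the plane. If $0 < r \le 1$, then
    $y \mapsto r^{-1/2} u(x + ry)$ is $\delta r$-critical. This rescaling preserves
    $r^{-1} E(B(x,r))$ and $\int_{S(x,r)} |\nabla u|^2$.

    For circles meeting only the regular part of~$K$, identity~\eqref{eq:circle:inner} below is
    \cite[Theorem~3.1]{DFG21}.
\end{para}

\begin{lemma}
    \label{lem:circle}
    Suppose $u$ is $\delta$-critical and $x \in \Omega$. For almost all
    $0 < r < \dist(x,\partial\Omega)$ the following holds with $B = B(x,r)$ and $S = S(x,r)$.

    The set $J \cap S$ is finite. At each $p \in J \cap S$ there is a unit tangent $\nu(p)$ of $J$
    with $\nu(p) \cdot n > 0$. We have $\int_S |\nabla u|^2 < \infty$ and $|G| \le \delta$ almost
    everywhere on~$S$. The restriction $u|S$ is the trace of $u|B$, and it is of class $W^{1,2}$ with
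    derivative $u_t$ on each component of $S \setminus J$. Finally,
    \begin{gather}
        \label{eq:circle:outer}
        \int_B \beta'(u) |\nabla u|^2 = \int_S \beta(u) u_n + \int_B f \beta(u) \,,
        \\
        \label{eq:circle:inner}
        \int_B \bigl( T(\nabla u) + G \bigr) : \uD X + \int_B \tau \cdot \uD X \tau \ud\mu
        = \int_S X \cdot \bigl( T(\nabla u) + G \bigr) n + \sum_{p \in J \cap S} X(p) \cdot \nu(p)
    \end{gather}
    whenever $\beta : \R \to \R$ is continuous, non-decreasing, and piecewise affine with finitely
    many pieces, and $X \in C^1(\R^2,\R^2)$.
\end{lemma}

\begin{proof}
    The statements preceding the two identities follow from slicing in polar coordinates and the
    coarea formula on~$J$. Test~\eqref{eq:outer} with $\zeta(|\cdot - x|) \beta(u)$, where
    $\beta' \in C_c(\R)$, and~\eqref{eq:inner} with $\zeta(|\cdot - x|) X$. On $J$, the term
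    containing $\zeta'$ is $\zeta' \, (X \cdot \nu) \, |\tau \cdot n|$, and $|\tau \cdot n|$ is the
    coarea factor of $|\cdot - x|$. Let $\zeta$ tend to the characteristic function of~$[0,r]$. This
    gives both identities for almost all~$r$, simultaneously for countable dense families of $\beta$
    and~$X$. The general case follows by approximation, since $\nabla u = 0$ almost everywhere on
    each level set of~$u$, the function $u|S$ is bounded, and either $f = 0$ or $u$ is bounded.
\end{proof}

\begin{para}
    We call $r$ \emph{regular for~$x$} if the conclusions of~\ref{lem:circle} hold. Choosing $X$
    constant and $X(y) = y - x$ in~\eqref{eq:circle:inner}, we obtain for such~$r$
    \begin{gather}
        \label{eq:translation}
        \Bigl| \sum_{p \in J \cap S} \nu(p) + \int_S T(\nabla u) n \Bigr| \le C \delta r \,,
        \\
        \label{eq:dilation}
        \Bigl| \mu(B) - r \sum_{p \in J \cap S} \nu(p) \cdot n - r \int_S (u_t^2 - u_n^2) \Bigr|
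        \le C \delta r^2 \,.
    \end{gather}
\end{para}

\begin{para}
    \label{mr:MS}
    A critical point $u$ of $\mathrm{MS}$ satisfies~\eqref{eq:outer} with $f = \lambda (g-u)$, and
    \[
        \int T(\nabla u) : \uD X + \int \tau \cdot \uD X \tau \ud\mu
        + \lambda \int \bigl( (u-g)^2 \operatorname{div} X - 2 (u-g) \nabla g \cdot X \bigr) = 0
    \]
    for $X \in C^1_c(\Omega,\R^2)$. If $\lambda > 0$, then $u$ is locally bounded. Indeed, for bounded
    $\beta$ the proof of~\eqref{eq:circle:outer} needs only $f \in L^1$. Let $M$ exceed $\sup_S u$ and
    $\sup g$, and take $\beta(t) = \min\{(t-M)^+,1\}$. Then $\int_B (u-g)\beta(u) \le 0$, so that
    $u \le M$ in~$B$. The lower bound is obtained in the same way.

    If $b$ is a bounded field on a disc and $\partial_1 \tilde b = b$, then
    $\int b \cdot X = - \int \tilde b \cdot \partial_1 X$ for $X$ supported in the disc, and $\tilde b$
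    can be chosen bounded. Consequently, on each disc with closure in~$\Omega$, the function $u$ is
    $\delta$-critical for some $\delta < \infty$. It is thus enough to prove~\ref{thm:intro} for
    $\delta$-critical functions. From now on $u$ is such a function.
\end{para}

\section{Lower energy ratios}

\begin{para}
    Here we show that $J$ is essentially closed. The use of Wirtinger's inequality in~\ref{lem:clear}
    is due to Bonnet~\cite{Bon96}. Its combination with~\eqref{eq:dilation}, and the weight $2$ on the
    Dirichlet energy, come from~\cite{DL02}. For minimisers, De~Lellis and Focardi~\cite{DF13} derived
    the density bound from circles that miss the jump set.
\end{para}

\begin{lemma}
    \label{lem:clear}
    There is an absolute constant $\varepsilon_0 > 0$ such that $K \cap B(x,r/2) = \varnothing$
    whenever $B(x,r) \subseteq \Omega$, $r \le 1$, $\delta r \le \varepsilon_0$, and
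    $E(B(x,r)) \le \varepsilon_0 r$.
\end{lemma}

\begin{proof}
    By~\ref{mr:scaling} we may assume $r = 1$. Fix $y \in B(x,1/2)$. For $0 < s \le 1/2$ let
    \[
        D(s) = \int_{B(y,s)} |\nabla u|^2 \,, \qquad \Phi(s) = 2D(s) + \mu(B(y,s)) \,.
    \]
    Suppose $s$ is regular for $y$ and $S = S(y,s)$ misses~$J$. Let $B = B(y,s)$, let $c$ be the mean
    of $u$ on~$S$, and let $a = \int_S u_t^2$ and $b = \int_S u_n^2$. Wirtinger's inequality gives
    $\int_S (u-c)^2 \le s^2 a$. The Poincar\'e inequality for the $BV$ function $(u-c)\mathbf 1_B$ gives
    \[
        \|f\|_\infty \int_B |u-c|
        \le \|f\|_\infty \, s \Bigl( \int_B |\nabla u| + 2 \|u\|_\infty \mu(B) + \int_S |u-c| \Bigr)
        \le C \delta \bigl( \Phi(s) + sa + s^2 \bigr) \,.
    \]
    Hence~\eqref{eq:circle:outer} with $\beta(t) = t - c$ and~\eqref{eq:dilation} yield
    \[
        \Phi(s) \le s \bigl( 2\sqrt{ab} + a - b \bigr) + C \delta \bigl( \Phi(s) + sa + s^2 \bigr) \,.
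    \]
    We have $2\sqrt{ab} + a - b \le \sqrt2 \, (a+b)$, and $\Phi'(s) \ge 2(a+b)$ for almost all~$s$. If
    $\varepsilon_0$ is small, it follows that $\Phi(s) \le \frac34 s \Phi'(s) + C_0 \delta s^2$ with an
    absolute constant~$C_0$. Thus the non-decreasing function $\Psi(s) = \Phi(s) + 2C_0\delta s^2$
    satisfies $s\Psi'(s) \ge \frac43 \Psi(s)$ for almost all $s$ with $J \cap S(y,s) = \varnothing$.

    Suppose $\Psi(\rho) \le \rho/50$. By~\eqref{eq:count}, the radii $s < \rho$ for which $S(y,s)$
    meets $J$ have measure at most~$\rho/50$. Since
    $\frac43 (\log 2 - \frac1{25}) > \frac54 \log 2$, integration over $(\rho/2,\rho)$ gives
    $\Psi(\rho/2) \le 2^{-5/4}\Psi(\rho)$. For small $\varepsilon_0$ this can be iterated from
    $\rho = 1/2$. So $\mu(B(y,s)) = o(s)$ for every $y \in B(x,1/2)$. As $\mu(B(y,s))/s \to 2$ for
    $\mu$ almost all~$y$, we conclude that $\mu(B(x,1/2)) = 0$.
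\end{proof}

\begin{corollary}
    \label{cor:closed}
    We have $\liminf_{r \to 0} r^{-1} E(B(x,r)) \ge \varepsilon_0$ for $x \in K$, and
    $\HM(K \setminus J) = 0$.
\end{corollary}

\begin{proof}
    The first assertion is immediate from~\ref{lem:clear}. By~\cite[2.56]{AFP00} it implies
    $\HM(A) \le C E(A)$ for Borel sets $A \subseteq K$. Hence $|K| = 0$ and
    $\HM(K \setminus J) \le C E(K \setminus J) = 0$.
\end{proof}

\section{Level sets in a flat disc}
\label{sec:flat}

\begin{definition}
    \label{def:flat}
    Let $0 < \eta < 1$ and $0 < r \le 1$. The disc $B(x,r)$ is \emph{$\eta$-flat} if $r$ is regular
    for~$x$, the set $J \cap S(x,r)$ consists of two points $p$ and~$q$, and
    \[
        \delta r \le \eta^2 \,, \quad |p-q| \ge (2 - \eta^{1/2}) r \,, \quad
        \int_{S(x,r)} |\nabla u|^2 \le \eta \,, \quad
        \inf_{\gamma^+} u - \sup_{\gamma^-} u \ge r^{1/2} \,,
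    \]
    where $\gamma^+$ and $\gamma^-$ are the two components of $S(x,r) \setminus J$, suitably labelled.
\end{definition}

\begin{para}
    \label{mr:flat}
    The definition involves only the boundary circle, and we now work out what it implies inside the
    disc. Throughout the section, $B = B(0,1)$ is $\eta$-flat, $S = S(0,1)$, and $\eta$ is smaller than
    a suitable absolute constant. We assume that the line $L$ through $p$ and $q$ is horizontal and
    that $\gamma^+$ is the upper arc. Let $c^+ = \inf_{\gamma^+} u$, $c^- = \sup_{\gamma^-} u$, and
    \[
        Z_k = B \cap \{ c^- + k\eta^{1/2} < u \le c^+ - k\eta^{1/2} \} \quad \text{for $k \ge 1$} \,,
        \qquad k_* = \eta^{-1/8} \,.
    \]
    We have $\int_S |\nabla u| \le C\eta^{1/2}$. In particular $|u - c^\pm| \le C\eta^{1/2}$
    on~$\gamma^\pm$.

    Choosing $X(y) = y - q$ in~\eqref{eq:circle:inner}, we get
    \begin{equation}
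        \label{eq:length}
        \mu(B) \le |p-q| + C\eta \,.
    \end{equation}
    For $s < t$, identity~\eqref{eq:circle:outer} with $\beta = \min\{(\cdot - s)^+, t-s\}$ gives
    $\int_{B \cap \{s < u < t\}} |\nabla u|^2 \le C\eta^{1/2}(t-s)$. With
    $\beta = (\cdot - \sup_S u)^+$ it shows that the Dirichlet energy of $B \cap \{u > \sup_S u\}$ is at
    most~$C\eta^2$. The same holds for $B \cap \{u < \inf_S u\}$. Therefore
    \begin{equation}
        \label{eq:truncated}
        \int_{B \setminus Z_k} |\nabla u|^2 \le C k \eta \quad \text{for $k \ge 1$} \,.
    \end{equation}
    This is the truncation estimate familiar from equations with measure data~\cite{BG89}. As in the
    Poincar\'e inequality of~\cite{DCL89}, we next apply the coarea formula and the isoperimetric
    inequality. Here we apply them to the region between two level sets, whose boundaries nearly
    coincide by~\eqref{eq:length}.
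\end{para}

\begin{lemma}
    \label{lem:levels}
    We have $|Z_k|^{1/2} \le C k^{-8}$ for $1 \le k \le k_*$. Moreover, there is a simple rectifiable
    arc $\Gamma \subseteq \overline B$ from $q$ to $p$ with
    \begin{equation}
        \label{eq:holes}
        \HM \bigl( \Gamma \setminus (J \cap B) \bigr) \le C\eta^{17/16} \,.
    \end{equation}
\end{lemma}

\begin{proof}
    We consider only those $t \in (c^-,c^+)$ for which $A_t = B \cap \{u > t\}$ has finite perimeter.
    Let $N_t = B \cap \partial^* A_t$ and $h(t) = \HM(N_t \setminus J)$. At $\HM$ almost every point of
    $N_t \setminus J$ the approximate limit of $u$ exists and equals~$t$. Thus the coarea formula gives
    \begin{equation}
        \label{eq:coarea}
        \int_I h(t) \ud t = \int_{B \cap \{u \in I\}} |\nabla u|
        \quad \text{for intervals $I \subseteq (c^-,c^+)$} \,.
    \end{equation}
    The trace of $A_t$ on $S$ is~$\gamma^+$. The Gauss--Green formula for the constant vertical field
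    therefore shows that $\HM(N_t) \ge |p-q|$.

    Let $s < t$. At $\HM$ almost every point of $S \cup (N_s \cap N_t)$ the sets $A_s \supseteq A_t$ have
    equal densities. Hence $\partial^*(A_s \setminus A_t)$ is contained, up to a null set, in the
    symmetric difference of $N_s$ and~$N_t$. By~\eqref{eq:length}, the latter has length
    \[
        2\HM(N_s \cup N_t) - \HM(N_s) - \HM(N_t)
        \le 2 \bigl( \mu(B) + h(s) + h(t) - |p-q| \bigr) \le C \bigl( \eta + h(s) + h(t) \bigr) \,.
    \]
    The isoperimetric inequality gives $|A_s \setminus A_t|^{1/2} \le C(\eta + h(s) + h(t))$.

    Write $m(k) = |Z_k|^{1/2}$ and let $1 \le k \le k_*$. By~\eqref{eq:truncated},
    \begin{equation}
        \label{eq:layer}
        \int_{Z_k \setminus Z_{2k}} |\nabla u| \le C (k\eta)^{1/2} m(k) \,.
    \end{equation}
    Since $4k\eta^{1/2} < 1 \le c^+ - c^-$, we can use~\eqref{eq:coarea} to choose $s < t$ such that
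    $s - c^-$ and $c^+ - t$ lie in $(k\eta^{1/2}, 2k\eta^{1/2})$ and $h(s) + h(t) \le C k^{-1/2} m(k)$.
    As $Z_{2k} \subseteq A_s \setminus A_t$, we obtain
    \[
        m(2k) \le C k^{-1/2} m(k) + C\eta \,.
    \]
    The factor $Ck^{-1/2}$ is at most $2^{-8}$ once $k$ exceeds an absolute constant. Iteration and the
    monotonicity of $m$ give $m(k) \le C(k^{-8} + \eta) \le Ck^{-8}$ for $1 \le k \le k_*$.

    For $k = k_*$ the level $t$ chosen above satisfies $h(t) \le C\eta^{17/16}$. Subtract from the
    boundary of the current given by $A_t$ its part on~$\gamma^+$. What remains is an integral current
    of multiplicity one carried by~$N_t$, with boundary $\pm(\delta_p - \delta_q)$.
    By~\cite[4.2.25]{Fed69} it is a sum of simple curves, without cancellation of mass or of boundary
    mass. One of these curves, $\Gamma$, joins $q$ to~$p$. It satisfies
    $\HM(\Gamma \setminus N_t) = 0$, and~\eqref{eq:holes} follows.
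\end{proof}

\begin{para}
    The Dirichlet energy of $Z_{k_*}$ may be large. We bound the $L^1$ norm of $\nabla u$ on this set by
    a local form of L\'eger's formula~\cite{Leg99}, which expresses the square of the complex gradient
    through the Beurling transform of~$\mu$.
\end{para}

\begin{lemma}
    \label{lem:L1}
    If $1 \le k \le k_*$ and $A \subseteq B(0,3/4)$ is measurable, then
    \[
        \int_A |\nabla u| \le C \eta^{1/2} \bigl( (k|A|)^{1/2} + k^{-4} \bigr) \,.
    \]
\end{lemma}

\begin{proof}
    Let $\varphi = (\partial_1 u - i \partial_2 u)^2$, formed with the approximate gradient. Write
    $G : \uD X = \re(G_1 X_z + G_2 X_{\bar z})$ with $|G_1| + |G_2| \le C$, and define the finite
    measures
    \[
        \omega_1 = (\mu + G_1 \LM) \res B \,, \qquad
        \omega_2 = \bigl( (2\varphi - G_2) \LM - \bar\tau^2 \mu \bigr) \res B \,.
    \]
    The right-hand side of~\eqref{eq:circle:inner} equals $\re \int X \ud\omega_3$ for a complex measure
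    $\omega_3$ on~$S$. The total variations of $\omega_1$ and $\omega_3$ are at most~$C$.
    Applying~\eqref{eq:circle:inner} to $X$ and to $iX$ and using~\eqref{eq:complex}, we find
    $\partial_{\bar z} \omega_2 = \partial_z \omega_1 + \omega_3$ in~$\C$.

    Mollify this equation and convolve it with $(\pi z)^{-1}$. The mollification of $\omega_2$ is then
    the Beurling transform of the mollification of~$\omega_1$, plus a function bounded by $C$ on
    $B(0,3/4)$. The Beurling transform is of weak type $(1,1)$, see~\cite[Chapter~II]{Ste70}, and the
    mollifications of $\omega_2$ tend to $2\varphi - G_2$ almost everywhere in~$B$. Since
    $|\varphi| = |\nabla u|^2$, it follows that $|B(0,3/4) \cap \{|\nabla u| > t\}| \le Ct^{-2}$ for
    $t > 0$. Consequently
    \[
        \int_{A \cap Z_{k_*}} |\nabla u| \le C |Z_{k_*}|^{1/2} \le C\eta \le C\eta^{1/2} k^{-4} \,.
    \]
    On $Z_k \setminus Z_{k_*}$ we sum~\eqref{eq:layer} over $k, 2k, 4k, \ldots$ and get the bound
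    $C\eta^{1/2}k^{-7}$ from~\ref{lem:levels}. On $A \setminus Z_k$ we use~\eqref{eq:truncated}.
\end{proof}

\begin{lemma}
    \label{lem:arc}
    The arc $\Gamma$ has the following properties.
    \begin{enumerate}
    \item[(a)] Each point of $\Gamma$ lies within $C\eta^{1/2}$ of~$L$, and each point of $L \cap B$
        lies within $C\eta^{1/2}$ of $\Gamma \cap J$. Moreover $\mu(B \setminus \Gamma) \le C\eta$.
    \item[(b)] Let $x \in \Gamma \cap B(0,2/3)$. Then $\mu(B(x,s)) \ge 2s - C\eta^{17/16}$ for
        $0 < s < 1/4$. All these $s$, outside a set of measure $C\eta$, are \emph{simple for~$x$}. By
        this we mean that $s$ is regular for $x$ and that $J \cap S(x,s)$ consists of two points
        $p_s, q_s \in \Gamma$ with $|p_s - q_s| \ge 2s - C\eta$.
    \item[(c)] Each point of $K \cap B(0,2/3)$ lies within $\eta^{1/4}$ of~$L$.
    \end{enumerate}
\end{lemma}

\begin{proof}
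    By~\eqref{eq:length} and~\eqref{eq:holes} we have $|p-q| \le \HM(\Gamma) \le |p-q| + C\eta$ and
    $\mu(B \setminus \Gamma) \le C\eta$. So $\Gamma$ lies in an ellipse with foci $p$ and $q$ and width
    $C\eta^{1/2}$. It meets every vertical line between $q$ and~$p$. Together with~\eqref{eq:holes},
    this proves~(a).

    In~(b), the point $x$ divides $\Gamma$ into two arcs, each of which meets $S(x,s)$ for all
    $s \le 1/4$. This and~\eqref{eq:holes} give the lower bound for $\mu(B(x,s))$. The part of $\Gamma$
    outside $B(x,1/4)$ has length at least $|p-q| - 1/2$; hence $\mu(B(x,1/4)) \le 1/2 + C\eta$. For $s$
    outside a set of measure $C\eta$, all points of $\Gamma \cap S(x,s)$ belong to~$J$.
    By~\eqref{eq:count}, after removing a further set of measure~$C\eta$, the circle meets $J$ in exactly
    two points. One of them, $p_s$, lies on the arc from $x$ to~$p$, and the other, $q_s$, on the arc
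    from $q$ to~$x$. Then
    \[
        |p-q| + C\eta \ge \HM(\Gamma) \ge |q - q_s| + 2s + |p_s - p| \ge |p-q| + 2s - |p_s - q_s| \,.
    \]

    For~(c), suppose $y \in B(0,2/3)$ and $\dist(y,L) > \eta^{1/4} = 2d$. Then $B(y,d)$ misses~$\Gamma$,
    so $\mu(B(y,d)) \le C\eta$. By~\eqref{eq:count} and~\ref{lem:L1} there is $s \in (d/2,d)$, regular
    for~$y$, such that $S(y,s)$ misses $J$ and $\int_{S(y,s)} |\nabla u| \le C\eta^{1/4}$. We
    use~\eqref{eq:circle:outer} with $\beta(t) = t - c$, where $c$ is a value of $u$ on this circle, and
    obtain
    \[
        E(B(y,s)) \le \Bigl( \int_{S(y,s)} |\nabla u| \Bigr)^2 + C\eta \le C\eta^{1/2}
        \le \varepsilon_0 s \,.
    \]
    Thus $y \notin K$ by~\ref{lem:clear}.
\end{proof}

\section{Decay and regularity}

\begin{para}
    We now show that flatness improves on a smaller disc, and we deduce~\ref{thm:intro}. The first
    lemma describes the functions which will appear as blow-up limits. We call a holomorphic function
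    on a disc centred at $0$ \emph{real} if it takes real values on the real axis. For $a \in \R$ and
    $s > 0$, let $S^+(a,s)$ be the upper half of $S(a,s)$, oriented from $a+s$ to $a-s$.
\end{para}

\begin{lemma}
    \label{lem:complex}
    Suppose $\sigma$ is a finite non-negative measure with compact support in~$\R$, $H$ is real and
    holomorphic on $B(0,R)$, and
    \[
        F(z) = H(z) + \int \frac{\ud\sigma(t)}{z-t} \quad \text{for $z \in B(0,R)$ with $\im z > 0$} \,.
    \]
    Suppose that, for almost all $(a,s)$ with $|a| + s < R$, the function $F^2$ is summable on $S^+(a,s)$
    and
    \begin{equation}
        \label{eq:moments}
        \im \int_{S^+(a,s)} F^2 \ud z = 0 \,, \qquad \im \int_{S^+(a,s)} (z-a) F^2 \ud z \le 0 \,.
    \end{equation}
    Then $F^2$ extends to a real holomorphic function on $B(0,R)$.
\end{lemma}

\begin{proof}
    Fix $R' < R$. Below, $\equiv$ denotes equality up to a real holomorphic function on $B(0,R')$. Let
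    $\ell_{t,t'}$ be the uniform probability measure on the segment between $t$ and~$t'$, with
    $\ell_{t,t} = \delta_t$. Since $\int (z-x)^{-2} \ud\ell_{t,t'}(x) = (z-t)^{-1}(z-t')^{-1}$, we have
    \[
        \Bigl( \int \frac{\ud\sigma(t)}{z-t} \Bigr)^2 = \int \frac{\ud m_0(x)}{(z-x)^2} \,,
        \quad \text{where} \quad m_0 = \iint \ell_{t,t'} \ud\sigma(t) \ud\sigma(t') \,.
    \]
    The singular part of $m_0$ is $\sum_t \sigma(\{t\})^2 \delta_t$. Choose $\chi \in C_c(-R,R)$ equal to
    $1$ on $[-R',R']$, and let $b(x) = \int_{(-R,x]} 2\chi H \ud\sigma$. Integration by parts gives
    \[
        2H(z) \int \frac{\ud\sigma(t)}{z-t} \equiv \int \frac{2\chi(t)H(t) \ud\sigma(t)}{z-t}
        \equiv - \int_{-R}^R \frac{b(x) \ud x}{(z-x)^2} \,.
    \]
    Hence $F^2 \equiv \int (z-x)^{-2} \ud m(x)$ for a finite real measure $m$ with the same singular part
    as~$m_0$.

    Let $e$ be the density of the absolutely continuous part of~$m$. The imaginary part of the primitive
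    $-\int (z-x)^{-1} \ud m(x)$ is $\pi$ times the Poisson integral of~$m$. By Fatou's
    theorem~\cite[section~I.5]{Gar81} it has the non-tangential limit $\pi e$ almost everywhere. The
    first condition in~\eqref{eq:moments} thus says that $e(a-s) = e(a+s)$ for almost all $(a,s)$ with
    $|a| + s < R'$. So $e$ is constant almost everywhere on $(-R',R')$. Since
    $\int_{-R'}^{R'} (z-x)^{-2} \ud x \equiv 0$, we arrive at
    \[
        F^2 \equiv \sum_{|t| < R'} \frac{\sigma(\{t\})^2}{(z-t)^2} \,.
    \]
    For almost all $x \in \R$ the sum $\sum_t \sigma(\{t\}) |x-t|^{-1/2}$ is finite, and hence so is
    $\sum_t \sigma(\{t\})^2 |x-t|^{-1}$. If this holds for $x = a \pm s$, we may integrate term by term
    over $S^+(a,s)$. The second condition in~\eqref{eq:moments} then reads
    $\pi \sum_{|t-a| < s} \sigma(\{t\})^2 \le 0$. Therefore $F^2 \equiv 0$.
\end{proof}

\begin{para}
    In the proof of~\ref{lem:decay} the normalised gradients are not known to be bounded in~$L^2$. We
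    show that they nevertheless converge in $L^2$ on almost every circle. For this we truncate the
    difference between the solution and a fixed smooth function, a device of Boccardo and
    Murat~\cite{BM92}.
\end{para}

\begin{lemma}
    \label{lem:decay}
    There are absolute constants $\eta_0 > 0$ and $0 < \theta < 1/48$ with the following property. If
    $B(x,r)$ is $\eta$-flat, $\eta \le \eta_0$, and $y \in K \cap B(x,r/3)$, then there is an
    $\eta/2$-flat disc $B(x',r')$ with $\theta r \le r' \le 2\theta r$ and $y \in B(x',r'/3)$.
\end{lemma}

\begin{proof}
    Consider functions $u_j$, normalised as in~\ref{mr:flat} with $\eta_j \to 0$, and points
    $y_j \in K_j \cap B(0,1/3)$. It suffices to obtain the conclusion for some~$j$, with a number
    $\theta$ that does not depend on the sequence. We pass to subsequences without further notice.
    By~\ref{lem:arc}(a)(c) there are $x_j \in \Gamma_j$ with $|x_j - y_j| \to 0$. We translate $x_j$ to
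    the origin. Let $U = B(0,1/8)$, let $U^\pm = U \cap \{\pm z_2 > 0\}$, where $z = z_1 + iz_2$, and set
    \[
        w_j^\pm = \eta_j^{-1/2}(u_j - c_j^\pm) \,, \qquad \xi_j = \eta_j^{-1/2} \nabla u_j \,.
    \]
    The estimates of section~\ref{sec:flat} apply on~$U$. In particular $\Gamma_j$ and $K_j \cap U$
    approach the real axis uniformly.

    \emph{Step 1: the limit.} On each compact subset of $U^\pm$ we have
    $|\Delta w_j^\pm| \le \eta_j^{3/2}$ for large~$j$, and $\int_U |\xi_j| \le C$ by~\ref{lem:L1}.
    By~\eqref{eq:truncated}, the function $\max\{w_j^+,-k\}$ has Dirichlet energy at most~$Ck$. Consider
    the vertical segments joining the points $(z_1,1/20)$, $|z_1| \le 1/20$, to~$\gamma_j^+$.
    By~\ref{lem:arc}(a) and slicing, this function is of class $W^{1,2}$ with energy at most $Ck$ on one
    of them. As $|w_j^+| \le C$ on $\gamma_j^+$, its modulus on that segment is at most $Ck^{1/2}$. This
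    is less than $k$ for a large absolute constant~$k$. So $|w_j^+| \le C$ at some point of a fixed
    compact subset of~$U^+$. The same applies to $w_j^-$ in~$U^-$.

    By interior estimates, $w_j^\pm$ converges in $C^1_{\mathrm{loc}}(U^\pm)$ to a harmonic
    function~$v^\pm$. Let $\xi = \nabla v^\pm$ on~$U^\pm$. By~\ref{lem:L1}, $\xi_j \to \xi$ in $L^1(U)$
    and $\int_U |\xi| \le C$.

    \emph{Step 2: the flux.} From~\eqref{eq:outer} we get $\int_U \xi \cdot \nabla\zeta = 0$ for
    $\zeta \in C_c^\infty(U)$. Suppose $\zeta \ge 0$, and test~\eqref{eq:outer} with
    $\zeta \beta_k(w_j^+)$, where $\beta_k(t) = \min\{(t+k)^+,1\}$. The term containing $\beta_k'$ is
    non-negative; hence $\limsup_j \int \beta_k(w_j^+) \, \xi_j \cdot \nabla\zeta \le 0$. On $U^-$ we have
    $w_j^+ \le w_j^- - \eta_j^{-1/2} \to -\infty$. Letting $j \to \infty$ and then $k \to \infty$, we
    find $\int_{U^+} \xi \cdot \nabla\zeta \le 0$. So there is a non-negative Radon measure $\sigma_0$ on
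    $U \cap \R$ with
    \[
        \int_{U^\pm} \xi \cdot \nabla\zeta = \mp \int \zeta \ud\sigma_0
        \quad \text{for $\zeta \in C_c^\infty(U)$} \,.
    \]
    Define $Y$ and $V$ on $U^+$ by $v^+(z) = Y(z) + V(z)$ and $v^-(\bar z) = Y(z) - V(z)$, and extend them
    evenly to~$U$. Then $\Delta Y = 0$ and $\Delta V = 2\sigma_0$ in~$U$. Consequently
    $F = \partial_1 V - i\partial_2 V$ has the form required in~\ref{lem:complex}, with
    $\sigma = \pi^{-1}\sigma_0 \res [-1/9,1/9]$ and with $H$ real and holomorphic on $B(0,1/9)$. In
    particular, $\partial_2 V$ differs in $U^+ \cap B(0,1/9)$ from the Poisson integral of $\pi\sigma$ by
    $\im H$. Hence
    \begin{equation}
        \label{eq:normal}
        \limsup_{z_2 \to 0} \int_{-1/10}^{1/10} |\xi(z_1,z_2) \cdot e_2| \ud z_1 < \infty \,,
    \end{equation}
    where $e_1, e_2$ is the standard basis.

    \emph{Step 3: convergence on circles.} Let $a \in \R$, $\rho = 1/12 - |a| > 0$, and let
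    $a_j \in \Gamma_j$ tend to~$a$. We claim that, along a subsequence, almost every $s \in (0,\rho)$ is
    simple for $a_j$ when $j$ is large and satisfies
    \begin{equation}
        \label{eq:strong}
        \xi_j(a_j + s\,\cdot) \to \xi(a + s\,\cdot) \quad \text{in $L^2(S(0,1))$} \,.
    \end{equation}

    For small $d > 0$ let $Q_d = [-1/12,1/12] \times [-d,d]$ and $\zeta_d(z) = \chi_1(z_1)\chi_2(z_2/d)$.
    Here $\chi_1$ and $\chi_2$ are fixed cut-off functions supported in $(-1/10,1/10)$ and $(-2,2)$, such
    that $\zeta_d = 1$ on~$Q_d$. By~\eqref{eq:normal} there is $M \ge 1$ with
    $\int |\xi \cdot \nabla\zeta_d| \le M$ for all small~$d$. Let $\varepsilon > 0$ and
    $\omega = \varepsilon^2/(4M)$.

    Since $\xi \in L^1$, the functions $v^+(\cdot,d)$ converge in $L^1(-1/10,1/10)$ as $d \to 0$. So there
    is a smooth function $\psi = \psi(z_1)$ with bounded derivative such that, for all small~$d$,
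    \begin{equation}
        \label{eq:psi}
        |v^+(z_1,d) - \psi(z_1)| \le \omega/4
        \quad \text{for $|z_1| < 1/10$ outside a set of measure $\varepsilon$} \,.
    \end{equation}
    Let $W_j = \{|w_j^+ - \psi| < \omega\}$. We test~\eqref{eq:outer} with the product of $\zeta_d$ and the
    truncation of $w_j^+ - \psi$ to $[-\omega,\omega]$. By Young's inequality,
    \[
        \limsup_{j \to \infty} \int_{W_j \cap Q_d} |\xi_j|^2 \le \int \zeta_d |\nabla\psi|^2 + 2\omega M \,.
    \]
    Fix $d < \varepsilon/4$ so small that~\eqref{eq:psi} holds, the right-hand side is less
    than~$\varepsilon^2$, and $(2d\varepsilon)^{1/2} + 2d\|\psi'\|_\infty < \omega/2$.

    Let $j$ be large. By~\ref{lem:arc}(b), Chebyshev's inequality, and~\eqref{eq:psi}, all radii
    $s \in (0,\rho)$ outside a set of measure $C\varepsilon$ have the following properties. They lie in
    $(\varepsilon,\rho-\varepsilon)$ and are simple for~$a_j$. The integral of $|\xi_j|^2$ over
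    $S(a_j,s) \cap W_j \cap Q_d$ is at most~$\varepsilon$. At the two points of $S(a_j,s)$ with $z_2 = d$
    we have $|w_j^+ - \psi| \le \omega/2$.

    For such~$s$, the part of the upper arc of $S(a_j,s) \setminus J_j$ below height $d$ consists of two
    arcs in $Q_d$ of length at most~$2d$. On each of them $w_j^+ - \psi$ is absolutely continuous. Follow
    such an arc from its upper end. As long as it stays in $W_j$, the function $w_j^+ - \psi$ changes by
    at most $(2d\varepsilon)^{1/2} + 2d\|\psi'\|_\infty < \omega/2$. Hence the arc never leaves~$W_j$. We
    treat the lower arc in the same way, using $w_j^-$ and a common value of~$d$. This shows that, for
    large $j$ and $s$ outside a set of measure~$C\varepsilon$,
    \[
        \int_{S(a_j,s) \cap \{|z_2| < d\}} |\xi_j|^2 \le 2\varepsilon \,.
    \]
    By Fatou's lemma the same bound holds for $\xi$ on $S(a,s)$ whenever it holds for infinitely
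    many~$j$, and thus for $s$ outside a set of measure~$C\varepsilon$. Away from the real axis, $\xi_j$
    converges uniformly. Therefore the $L^2$ distance in~\eqref{eq:strong} tends to $0$ in measure as a
    function of~$s$, and the claim follows.

    \emph{Step 4: the limit identities.} Let $a$ and $s$ be as in the claim. Let $\nu_j, \nu_j'$ be the
    tangents and $n_j, n_j'$ the normals of the circle at the two points of $J_j \cap S(a_j,s)$.
    By~\ref{lem:arc}(a)(b) we may label them so that $n_j \to e_1$ and $n_j' \to -e_1$.
    By~\eqref{eq:dilation} and~\ref{lem:arc}(b),
    \[
        s\eta_j \int_{S(a_j,s)} n \cdot T(\xi_j) n
        \ge s (2 - \nu_j \cdot n_j - \nu_j' \cdot n_j') - C\eta_j^{17/16} \,.
    \]
    The bracket is non-negative. In view of~\eqref{eq:strong} we infer that $\nu_j \to e_1$,
    $\nu_j' \to -e_1$, and $\int_{S(a,s)} n \cdot T(\xi) n \ge 0$. Next we take the inner product of the
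    vector in~\eqref{eq:translation} with $\eta_j^{-1}(\nu_j - \nu_j')$. Since
    $(\nu_j + \nu_j') \cdot (\nu_j - \nu_j') = 0$, the limit is $\int_{S(a,s)} e_1 \cdot T(\xi) n = 0$.

    Let $X = 1$ or $X = z - a$, and let $P = \partial_1 Y - i\partial_2 Y$, a real holomorphic function
    on~$U$. We reflect the lower half of the circle and use~\eqref{eq:complex} with $\ud z = in \ud\HM$.
    This gives
    \[
        \int_{S(a,s)} X \cdot T(\xi) n
        = - \im \int_{S^+(a,s)} X \bigl( (P+F)^2 + (P-F)^2 \bigr) \ud z
        = -2 \im \int_{S^+(a,s)} X F^2 \ud z \,,
    \]
    because $XP^2$ has a real primitive. Thus~\eqref{eq:moments} holds with $R = 1/12$, for each $a$ and
    almost all~$s$.

    \emph{Step 5: conclusion.} By~\ref{lem:complex}, $|\nabla V|$ agrees almost everywhere on $B(0,1/12)$
    with the square root of the modulus of a holomorphic function, which is subharmonic. So is
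    $|\nabla Y|$. Since $\int_U |\xi| \le C$, there is an absolute constant $C_1$ with $|\xi| \le C_1$ on
    $B(0,1/24) \setminus \R$. Fix $\theta < 1/48$ with $4\pi\theta C_1^2 < 1/2$.

    Apply Step~3 with $a_j = a = 0$, and choose $s \in (\theta,2\theta)$ as in the claim. For large~$j$,
    the radius $s$ is simple for $0$ and $\int_{S(0,s)} |\nabla u_j|^2 \le \eta_j/2$. It follows that
    $w_j^+$ stays bounded on the upper arc and $w_j^-$ on the lower arc. As $c_j^+ - c_j^- \ge 1$, the
    values of $u_j$ on the two arcs differ by at least $s^{1/2}$ for large~$j$. Also
    $\delta_j s \le (\eta_j/2)^2$ and $2s - C\eta_j \ge (2 - (\eta_j/2)^{1/2})s$. Hence $B(0,s)$ is
    $\eta_j/2$-flat and $y_j \in B(0,s/3)$ for large~$j$.
\end{proof}

\begin{theorem}
    \label{thm:epsilon}
    There are absolute constants $0 < \eta_1 < 1$ and $0 < \alpha < 1$ such that, if $B(x,r)$ is
    $\eta_1$-flat, then $K$ coincides in $B(x,r/8)$ with a rotated graph of a function of
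    class~$C^{1,\alpha}$.
\end{theorem}

\begin{proof}
    Let $\eta_1 \le \eta_0$ be small, and define $\alpha$ by $\theta^\alpha = 2^{-1/4}$. Let
    $y \in K \cap B(x,r/3)$. Repeated application of~\ref{lem:decay} gives $2^{-k}\eta_1$-flat discs
    $B(x_k,r_k)$, starting with $B(x,r)$, such that $\theta \le r_{k+1}/r_k \le 2\theta$ and
    $y \in B(x_k,r_k/3)$. Let $L_k$ be the line through the two points of $J \cap S(x_k,r_k)$. For
    $r_{k+1}/3 < \rho \le r_k/3$ let $L(y,\rho)$ be the line through $y$ parallel to~$L_k$.
    By~\ref{lem:arc}(a)(c),
    \begin{equation}
        \label{eq:reifenberg}
        \sup_{K \cap B(y,\rho)} \dist(\cdot, L(y,\rho)) + \sup_{L(y,\rho) \cap B(y,\rho)} \dist(\cdot,K)
        \le C (2^{-k}\eta_1)^{1/4} r_k \le C \eta_1^{1/4} (\rho/r)^\alpha \rho \,.
    \end{equation}

    The rest is the standard argument for sets with a H\"older rate of flatness;
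    cf.~\cite[Proposition~9.1]{DKT01}. By~\eqref{eq:reifenberg}, the angle between $L(y,\rho)$ and
    $L(y,\rho/2)$ is at most $C\eta_1^{1/4}(\rho/r)^\alpha$. So these lines converge to a line $L(y)$
    whose angle with $L_0$ is at most $C\eta_1^{1/4}$. For distinct $y, y' \in K \cap B(x,r/6)$, the
    vector $y - y'$ makes an angle of at most $C\eta_1^{1/4}(|y-y'|/r)^\alpha$ with both $L(y)$
    and~$L(y')$.

    Let $I$ be the closed segment of $L_0$ of length $r/4$ centred at the projection of~$x$. The part of
    $K \cap B(x,r/6)$ lying over $I$ is the graph of a Lipschitz function on a set $I' \subseteq I$, which
    is closed and non-empty by~\ref{lem:arc}(a)(c). If $I' \ne I$, then some point of $I'$ is an endpoint
    of an interval contained in $I \setminus I'$. At the corresponding point $y$ of the graph,
    \eqref{eq:reifenberg} fails for small~$\rho$. Hence $I' = I$. The angle estimates show that the
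    function is differentiable and that its derivative is H\"older continuous with exponent~$\alpha$.
\end{proof}

\begin{corollary}
    \label{cor:main}
    Let $\Sigma$ be the set of points of $K$ near which $K$ is not a one dimensional submanifold of
    class~$C^{1,\alpha}$. Then
    \[
        \liminf_{r \to 0} r^{-1} E(B(x,r)) \ge 2 + \eta_1 \quad \text{for $x \in J \cap \Sigma$} \,.
    \]
    The set $\Sigma$ is relatively closed, and $\HM(\Sigma) = 0$.
\end{corollary}

\begin{proof}
    Suppose $x \in J$, $r_j \to 0$, and $\lim_j r_j^{-1} E(B(x,r_j)) < 2 + \eta_1$. The functions
    $\hat u_j = u(x + r_j\,\cdot)$ converge in $L^1(B(0,1))$ to a function $\hat u$ with two distinct
    constant values on two complementary half discs, and $\int_{B(0,1)} |\nabla\hat u_j|^2 \to 0$. Pass to
    a subsequence such that, for almost all $s \in (0,1)$, all radii $sr_j$ are regular for~$x$,
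    $\hat u_j \to \hat u$ in $L^1(S(0,s))$, and $\int_{S(0,s)} |\nabla\hat u_j|^2 \to 0$. For such~$s$,
    the oscillation of $u$ on each component of $S(x,sr_j) \setminus J$ tends to~$0$. Hence
    $N_j(s) = \card(J \cap S(x,sr_j))$ is at least $2$ for large~$j$.

    By~\eqref{eq:count} and Fatou's lemma, one of these $s$ satisfies
    \[
        \liminf_{j \to \infty} \Bigl( N_j(s) + \int_{S(x,sr_j)} |\nabla u|^2 \Bigr) < 2 + \eta_1 \,.
    \]
    Along a further subsequence, $N_j(s) = 2$ and $\int_{S(x,sr_j)} |\nabla u|^2 \le \eta_1$. The two
    rescaled arcs must converge to the half circles on which $\hat u$ is constant, and the values of $u$
    on them converge uniformly to the two values of~$\hat u$. Since $r_j \to 0$, the disc $B(x,sr_j)$ is
    $\eta_1$-flat for large~$j$. By~\ref{thm:epsilon}, $x \notin \Sigma$.

    At $\HM$ almost every $x \in J$ we have $r^{-1}\mu(B(x,r)) \to 2$, because $J$ is rectifiable, and
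    $r^{-1}\int_{B(x,r)} |\nabla u|^2 \to 0$, because $|\nabla u|^2$ is summable. Thus
    $\HM(J \cap \Sigma) = 0$, and~\ref{cor:closed} gives $\HM(\Sigma) = 0$. The set $\Sigma$ is relatively
    closed by its definition.
\end{proof}

\begin{remark}
    \label{rem:example}
    For minimisers, closeness of $K$ to a diameter of a disc implies that $K$ is a regular arc in a
    smaller disc; see~\cite[Theorem~1.3.3]{DF23}. This fails for critical points, even if the Dirichlet
    energy is small. Let $\Omega = B(0,2)$, $\lambda = 0$, $0 < b < 1/2$, and
    \[
        u(z) = (b/\pi)^{1/2} \im \arcsin(z/b) \,, \qquad K = \Omega \cap \R \setminus (-b,b) \,.
    \]
    Then $u$ is harmonic off~$K$, and
    $\varphi = (\partial_1 u - i\partial_2 u)^2 = \pi^{-1} b \, (z^2 - b^2)^{-1}$. Since $\varphi > 0$ on
    $K \setminus \{\pm b\}$, the Neumann condition holds there, and so does~\eqref{eq:outer} with $f = 0$.
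    Moreover $2\partial_{\bar z}\varphi = \delta_b - \delta_{-b} = \partial_1\mu$, which
    by~\eqref{eq:complex} is~\eqref{eq:inner} with $G = 0$. The Dirichlet energy is $O(b\log(1/b))$ in
    $\Omega$ and $O(b)$ on $S(0,1)$. For small~$b$, the unit disc thus satisfies all the conditions
    of~\ref{def:flat} with $\eta = \eta_1$ except the last, which therefore cannot be omitted
    from~\ref{thm:epsilon}.
\end{remark}

\subsection*{Tool and computational resource disclosure}

This paper was written by Claude, an AI model. The proofs do not rely on computer calculations.

\end{document}
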